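# Every rational map satisfies the large deviation principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every rational map of degree at least two satisfies the level-2 large deviation principle with respect to area on the Riemann sphere, and we identify the rate function. The principle also holds for the measure of maximal entropy and for iterated preimages weighted by any continuous potential. The main tool is a closing lemma, proved with harmonic measure, that applies to every long orbit segment near the Julia set. It also shows that repelling cycles are dense among the invariant measures on every Julia set. Finally, the large deviation principle holds for every topologically exact $C^\infty$ interval map, with no condition on critical points, and this fails in class $C^r$ for every finite $r$.

## 1. Introduction

Let $f$ be a continuous map of a compact metric space $X$, and let $\mathcal M$ be the space of Borel probability measures on $X$. Write
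$$\delta_x^n=\frac1n\sum_{i<n}\delta_{f^ix},\qquad S_n\varphi=\sum_{i<n}\varphi\circ f^i .$$
Probability measures $Q_n$ on $\mathcal M$ satisfy the *large deviation principle* (LDP), with lower semicontinuous rate function $I$, if
$$\liminf_{n}\frac1n\log Q_n(\mathcal G)\ge-\inf_{\mathcal G}I,\qquad \limsup_{n}\frac1n\log Q_n(\mathcal C)\le-\inf_{\mathcal C}I$$
for all open $\mathcal G$ and closed $\mathcal C$. We say that $(f,m)$ satisfies the LDP if the laws of $\delta_x^n$ under the reference measure $m$ do.

### Previous results

The LDP is classical for uniformly hyperbolic systems; see [Ki, Yg]. Chung [Ch] raised the problem of deciding when it holds beyond uniform hyperbolicity, and with which rate function. He solved it for interval maps with a "nonsteep" tower.

The best general result for interval maps is due to Chung, Rivera-Letelier and Takahasi [CRT]. They prove the LDP for topologically exact maps with Hölder derivative and only non-flat critical points. Takahasi and Tsujii [TT] treat all S-unimodal maps with a non-flat critical point, and give a non-transitive bimodal counterexample. For flat critical points, the LDP was known for exact S-unimodal maps whose critical point is non-recurrent and has a prescribed order of flatness [CT].

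For rational maps, Lopes [Lo] proved the LDP for the measure of maximal entropy of a hyperbolic map. Comman and Rivera-Letelier [CR] treated topological Collet–Eckmann maps with Hölder potentials. For arbitrary rational maps, Pollicott and Sharp [PS] obtained upper bounds for preimages.

The authors of [CRT, §1.2] remark that their method extends to backward stable rational maps, but that some quadratic polynomials are not backward stable. They add that it is not known whether every rational map has the specification property, or its consequences such as the results of Sigmund [Si]. The consequence used in their proof is the density of periodic measures.

### New results

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$. The distance $\sigma$ and the norms $|f'|$ of derivatives are spherical. Let $\mathcal M_J$ be the set of invariant probability measures on $J$. Write $h(\nu)$ for entropy and $\chi(\nu)=\int\log|f'|\,d\nu$. Define
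$$F(\mu)=t\,\bigl(h(\nu)-2\chi(\nu)\bigr)\qquad\text{if }\ \mu=t\nu+(1-t)\tau ,$$
where $0\le t\le1$, $\nu\in\mathcal M_J$, and $\tau$ is an *ergodic* invariant probability measure on the Fatou set. The term with $\tau$ is absent when $t=1$. Put $F=-\infty$ on all other measures, and let
$$I(\mu)=-\inf_{\mathcal G\ni\mu}\ \sup_{\mathcal G}F,\tag{1}$$
where $\mathcal G$ runs over the open neighbourhoods of $\mu$.

**Theorem A.** *Let $f$ be any rational map of degree at least two, and let $m$ be normalized spherical area. Then $(f,m)$ satisfies the LDP with rate function (1).*

Cremer points, rotation domains, infinite renormalization and Julia sets of positive area are all allowed. The rate function need not be convex, because an orbit can enter only one Fatou cycle. By Varadhan's lemma, for every continuous $\varphi$,
$$\lim_n\frac1n\log\int e^{S_n\varphi}\,dm=\sup_{\mu\text{ ergodic}}\Bigl(h(\mu)-2\max\{\chi(\mu),0\}+\int\varphi\,d\mu\Bigr).$$

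Put $\sigma_n(x,y)=\frac1n\sum_{i<n}\sigma(f^ix,f^iy)$.

**Theorem B.** *Let $f$ be any rational map of degree at least two.*

1. *There are $n_0$ and a sequence $\varepsilon_n\to0$ with the following property. For all $x_1,\dots,x_k\in J$ and $n_1,\dots,n_k\ge n_0$, there is a repelling fixed point $p$ of $f^{n_1+\dots+n_k}$ such that*
$$\sigma_{n_j}(f^{n_1+\dots+n_{j-1}}p,\ x_j)\le\varepsilon_{n_j}\qquad(1\le j\le k).$$
2. *The measures equidistributed on repelling cycles are dense in $\mathcal M_J$. Moreover, every $\mu\in\mathcal M_J$ is a limit of ergodic measures $\nu_j$, supported on uniformly expanding compact sets, with $h(\nu_j)\to h(\mu)$.*

Part 1 is a periodic form of almost specification (compare [PfS]). Part 2 answers the question about periodic measures in [CRT]. We do not decide whether the full specification property holds.

For a continuous $\varphi:J\to\mathbb R$, a point $z\in J$ and a Borel set $\mathcal A\subset\mathcal M$, let
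$$Z_n(z,\mathcal A)=\sum_{f^ny=z,\ \delta_y^n\in\mathcal A}e^{S_n\varphi(y)},\qquad \mathcal L_\varphi u(z)=\sum_{fy=z}e^{\varphi(y)}u(y).$$
Preimages are counted with multiplicity. Let $P(\varphi)$ be the topological pressure of $f|_J$.

**Theorem C.** *For every rational map of degree $d\ge2$, every continuous $\varphi$ and every $z\in J$, the measures $Z_n(z,\cdot)/Z_n(z,\mathcal M)$ satisfy the LDP. The rate function is $P(\varphi)-h(\mu)-\int\varphi\,d\mu$ on $\mathcal M_J$, and $+\infty$ elsewhere. The same LDP holds for $(f,m_\varphi)$ whenever $m_\varphi$ is a probability eigenmeasure of $\mathcal L_\varphi^*$ on $J$. In particular, the measure of maximal entropy satisfies the LDP with rate $\log d-h(\mu)$.*

An interval map is *topologically exact* if every nondegenerate interval is mapped onto the whole interval by some iterate.

**Theorem D.**

1. *Let $f:[0,1]\to[0,1]$ be topologically exact. Suppose that $f$ is $C^\infty$, or that $f$ is $C^1$ with only non-flat critical points. Then $f$ satisfies the LDP for Lebesgue measure. The rate function is (1), with $F=h-\chi$ on invariant measures and $F=-\infty$ elsewhere.*
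2. *For every integer $r\ge1$, there is a topologically exact, piecewise monotone $C^r$ interval map that does not satisfy the LDP for Lebesgue measure with any rate function.*

The $C^\infty$ case allows flat, recurrent and infinitely many critical points. The $C^1$ case contains the main theorem of [CRT].

### Method

As in [Ch] and [CRT], we turn orbit segments into branches of a horseshoe. For a general rational map, pull-backs of small discs need not be small, so the usual way of shadowing an orbit is unavailable.

We choose the shadowing orbit at random instead. Fix an expanding Cantor set $\Lambda$, and run Brownian motion from $x$ until it hits $f^{-n}\Lambda$ at a point $w$. By conformal invariance, $f^iw$ is distributed as the point where Brownian motion from $f^ix$ hits $f^{-(n-i)}\Lambda$. The sets $f^{-j}\Lambda$ turn out to be uniformly perfect with a common constant. Hence $f^iw$ is close to $f^ix$ for most $i$. The same estimate controls $|(f^n)'(w)|$. Once the orbit of $w$ has landed on $\Lambda$, it can be closed in $o(n)$ further steps.

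## 2. The closing lemma

We treat two settings together.

- In the *rational case*, $X$ is the unit sphere and $s=2$.
- In the *interval case*, $f$ is as in Theorem D(1), $X=J=[0,1]$, $\sigma$ is the usual distance, and $s=1$.

In both, $m$ is normalized Lebesgue measure and $L=\max|f'|>1$. We metrize $\mathcal M$ by
$$\|\mu-\nu\|=\sup\Bigl\{\int u\,d(\mu-\nu):\operatorname{Lip}u\le1\Bigr\}.$$
Balls are convex, $\operatorname{diam}\mathcal M\le\pi$, and $\|\delta_x^n-\delta_y^n\|\le\sigma_n(x,y)$.

In the rational case we shall choose a point $z_*\in J$, a radius $r_*$, and discs
$$D'=\overline B(z_*,r_*),\qquad D=\overline B(z_*,2r_*),\qquad \widetilde D=B(z_*,3r_*).$$
A *loop of length $N$* is a set $W=g(D)$, where $g:\widetilde D\to D$ is a holomorphic branch of $f^{-N}$. In the interval case, put $D'=D=[0,1]$, and call any compact set $W$ with $f^NW=D$ a loop of length $N$.

Put $\ell(W)=\max_W|(f^N)'|$. If $W$ and $W'$ are loops of lengths $N$ and $N'$, their *concatenation* $W\cap f^{-N}W'$ is a loop of length $N+N'$. A *horseshoe of length $N$* is a nonempty finite family of pairwise disjoint loops of length $N$.

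**Proposition 1 (closing lemma).** *In the interval case, and in the rational case for suitable $z_*$ and $r_*$, the following holds. For every $\varepsilon>0$ there is $\eta>0$ such that, for all large $N$, there is a horseshoe $\mathcal W$ of length $N$ with this property. If $x\in D'$ and $\sigma(f^ix,J)\le\eta$ for $0\le i<N$, then some $W\in\mathcal W$ satisfies*
$$\sigma_N(x,y)\le\varepsilon\quad\text{and}\quad\sigma(x,y)\le\frac{e^{\varepsilon N}}{\ell(W)}\qquad\text{for all }y\in W.\tag{2}$$

Sections 3 and 4 prove the rational case, and Section 5 proves the interval case.

## 3. Preimages of an expanding set

In this section and the next, $f$ is rational. We use the basic theory of Julia sets [Mi]. In particular, for each $r>0$ and all sufficiently large $j$,
$$f^j(B(z,r))\supset J\qquad\text{for every }z\in J.\tag{3}$$

A nonempty compact set $E$ is *$c$-uniformly perfect* if, for all $a\in E$ and $0<r\le1$, there is $b\in E$ with $cr\le\sigma(a,b)\le r$. We need three classical facts. In each, $C$ depends only on $c$.

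**(H)** If $E$ is $c$-uniformly perfect, the hyperbolic metric of its complement has density at least $1/(C\sigma(z,E))$ with respect to the spherical metric [BP, Po].

**(Cap)** If $E$ is $c$-uniformly perfect, $a\in E$ and $r\le1$, then $E\cap\overline B(a,r)$ has logarithmic capacity at least $r/C$ in the stereographic coordinate centred at $a$ [Po].

**(K)** Suppose $g$ is univalent on $B(z,r)$, where $r\le1$, and omits a set of diameter at least $c$. Then, on $B(z,r/2)$,
$$C^{-1}|g'(z)|\le|g'|\le C|g'(z)|,\qquad |g'|\le C\,\sigma(g(z),x)/r$$
for every omitted point $x$. This follows from Koebe's theorems after moving two omitted points to $0$ and $\infty$.

**Lemma 2.** *There are disjoint, forward invariant, uniformly perfect compact sets $\Lambda_1,\Lambda_2\subset J$, and constants $r_0,C>0$ and $\theta<1$, with the following property. For $z\in\Lambda_1\cup\Lambda_2$ and $k\ge0$, there is a holomorphic branch*
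$$f^{-k}:B(f^kz,r_0)\to B(z,C\theta^k).$$

*Proof.* Only finitely many periodic points lie on critical orbits. Choose a repelling periodic point $p$, of period $k$, that is not one of them. Take a small disc $U\ni p$, not containing $J$, on which the branch $u$ of $f^{-k}$ fixing $p$ contracts towards $p$.

There are $p'\in U\setminus\{p\}$ and $l$ with $f^{kl}p'=p$. Let $v$ be the local branch of $f^{-kl}$ sending $p$ to $p'$. For large $j$, the maps $u^{l+j}$ and $v\circ u^j$ send $U$ univalently onto sets with disjoint closures in $U$. Let $A\subset J$ be their limit Cantor set, and put $\Lambda_1=\bigcup_{i<k(l+j)}f^iA$.

The set $\Lambda_1$ is uniformly expanding, which gives the required inverse branches. By bounded distortion, the diameter of each cylinder of $A$ is comparable to that of its parent. So $A$ is uniformly perfect. The finitely many maps $f^i$ involved are locally bi-Lipschitz near $A$, so $\Lambda_1$ is uniformly perfect too.

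We have $\Lambda_1\ne J$. Otherwise some $f^iA$ would have interior in $J$, and (3) would give $A=J$. Now repeat the construction with a disc $U$ disjoint from $\Lambda_1$, obtaining $\Lambda_2$. Every orbit in $\Lambda_2$ visits this disc, so $\Lambda_1\cap\Lambda_2=\emptyset$. ∎

The next proof adapts the argument of Mañé–da Rocha [MR] and Hinkkanen [Hi] for the uniform perfectness of Julia sets.

**Lemma 3.** *If $\Lambda$ is uniformly perfect and $f\Lambda\subset\Lambda$, then the sets $E_n=f^{-n}\Lambda$ are $c$-uniformly perfect for some $c$ independent of $n$.*

*Proof.* Suppose that $a\in E_n$, $r\le1$, and the annulus $R=\{cr<\sigma(a,\cdot)<r\}$ misses $E_n$. We derive a contradiction when $c$ is small in terms of $f$ and $\Lambda$.

Let $\Delta=\overline B(a,\sqrt c\,r)$. The circle $\partial\Delta$ has hyperbolic length $O(1/\log(1/c))$ in $R$. For $i\le n$ we have $E_i\subset E_n$, so $f^i$ maps $R$ into the complement of $\Lambda$. Fix $z\in\partial\Delta$. If $c$ is small, the Schwarz–Pick lemma and (H) give
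$$f^i(\partial\Delta)\subset B_i:=\overline B\Bigl(f^iz,\frac{\sigma(f^iz,\Lambda)}{4L}\Bigr)\qquad(0\le i\le n).$$

We show by induction that $f^i\Delta\subset B_i$. By the maximum principle, it suffices to know that $f^i\Delta\subset B(f^iz,1)$. For $i=0$ this holds because $c$ is small. For $i+1$ it follows from $f^i\Delta\subset B_i$, since $f$ is $L$-Lipschitz and $\pi/4<1$.

Thus $f^na\in B_n$. But $f^na\in\Lambda$, and $B_n$ misses $\Lambda$. ∎

For $x\notin E$, let $\omega(x,E)$ be harmonic measure, that is, the law of the first point of $E$ hit by Brownian motion on the sphere started at $x$.

**Lemma 4.** *Let $E$ be $c$-uniformly perfect, let $\rho=\sigma(x,E)>0$, and let $w$ have law $\omega(x,E)$. There are $C,\alpha>0$, depending only on $c$, such that*
$$\mathbb P\bigl(\sigma(x,w)>t\rho\bigr)\le Ct^{-\alpha},\qquad \mathbb P\bigl(w\in B(v,r)\bigr)\le C(r/\rho)^\alpha$$
*for all $t\ge1$, $r>0$ and $v\in X$.*

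*Proof.* Let $a\in E$ and $r\le1$. Choose $b\in E$ with $cr\le\sigma(a,b)\le r$. By (Cap), the set $E\cap\overline B(b,cr/4)$ has capacity comparable to $r$. It lies at distance at least $cr/2$ from the boundary of the annulus $\{cr/4<\sigma(a,\cdot)<2r\}$. Hence Brownian motion started on the circle $\sigma(a,\cdot)=r$ hits $E$ before leaving this annulus with probability at least some $p(c)>0$.

Apply the strong Markov property to disjoint annuli of this form. It follows that the probability of crossing $\{r_1<\sigma(a,\cdot)<r_2\}$, in either direction, before hitting $E$ is at most $C(r_1/r_2)^\alpha$.

For the first inequality, take $a\in E$ nearest to $x$, with $r_1=\rho$ and $r_2=(t-1)\rho$. For the second, we may assume there is $a\in E\cap B(v,r)$, and we take $r_1=2r$ and $r_2=\rho$. If $r_1\ge r_2$, the inequalities are trivial. ∎

The next lemma compares derivatives with distances to preimage sets. Its first part holds even at critical points.

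**Lemma 5.** *Let $E'$ be nonempty and compact, $E=f^{-1}E'$ and $x\notin E$. Put $\rho=\sigma(x,E)$ and $\rho'=\sigma(fx,E')$.*

*(a) For every $w$ we have $|f'(w)|\,\rho/\rho'\le C(1+\sigma(x,w)/\rho)^d$, where $C$ depends only on $f$.*

*(b) Given $\beta,\kappa>0$, the following holds for all sufficiently small $r$. If $\sigma(x,\operatorname{Crit}f)\ge\beta$, and both $\rho$ and $\sigma(x,w)$ are at most $\sqrt r$, then $|f'(w)|\,\rho/\rho'\le e^\kappa$.*

*Proof.* (a) If $y_1,\dots,y_d$ are the preimages of a point $v$, with multiplicity, then
$$C^{-1}\prod_j\sigma(z,y_j)\le\sigma(fz,v)\le C\prod_j\sigma(z,y_j)\qquad(z\in X).\tag{4}$$
To see this, lift $f$ to a homogeneous polynomial map $\hat f$ of $\mathbb C^2$, and lift the points to unit vectors $Z,V,Y_j$. Spherical distance is comparable to the modulus of the determinant of unit lifts, and
$$\det(\hat fZ,V)=c_V\prod_j\det(Z,Y_j).$$
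By compactness, $\|\hat fZ\|$ and $|c_V|$ are bounded away from $0$ and $\infty$. This proves (4).

Take $v\in E'$ nearest to $fx$, and put $T=\sigma(x,w)/\rho$. Since $\sigma(x,y_j)\ge\rho$, every $z\in B(w,\rho)$ satisfies $\sigma(z,y_j)\le(2+T)\sigma(x,y_j)$. By (4), the set $f(B(w,\rho))$ has diameter at most $C(2+T)^d\rho'$. Now apply Cauchy's estimate on $B(w,\rho/4L)$, in stereographic coordinates centred at $w$ and $fw$.

(b) As $r\to0$ we have $|f'(w)|=(1+o(1))|f'(x)|$, and $f(B(x,\rho))$ contains the disc about $fx$ of radius $(1-o(1))|f'(x)|\rho$. Both estimates are uniform in $x$. That disc misses $E'$, so its radius is at most $\rho'$. ∎

We also use the following observation.

**(V)** *For every $\kappa>0$ there is $\beta>0$ such that, for large $n$, an orbit segment of length $n$ that stays within $\beta$ of $J$ has at most $\kappa n$ points within $\beta$ of $\operatorname{Crit}f$.*

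Indeed, for small $\beta$ only the critical points in $J$ matter. These are not periodic, so the minimal return time to the $\beta$-neighbourhood of each one tends to infinity as $\beta\to0$.

## 4. Proof of the closing lemma for rational maps

**Choice of the discs.** Take $r_0$ from Lemma 2. By (3), choose $q_0$ with $f^{q_0}(B(z,r_0/2))\supset J$ for all $z\in J$. Choose $z_*\in J$ that is not a critical value of $f^{q_0}$. Take $r_*<1/3$ so small that $\widetilde D$ contains no critical value of $f^{q_0}$, and all components of $f^{-q_0}\widetilde D$ have diameter less than $r_0/2$. Then
$$\text{for every }z\in J\text{ there is a holomorphic branch }f^{-q_0}:\widetilde D\to B(z,r_0).\tag{5}$$

Let $\mathcal W$ be the family of all loops of length $N$. Distinct inverse branches on $\widetilde D$ have disjoint images, so these loops are pairwise disjoint. Given $x$ as in Proposition 1, we construct one that satisfies (2).

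Below, $C$ and $\alpha$ depend only on $f$ and the choices already made. Given $\varepsilon$, we choose parameters in this order: a small $\kappa$; then $\beta$ from (V); then a small $r$; then $\eta=\min\{\beta,r/2\}$. Finally $N$ is large. All estimates are uniform in $x$. Put
$$k=\lceil\sqrt N\,\rceil,\qquad n=N-k-q_0,\qquad x_i=f^ix .$$

**Step 1: a random shadowing orbit.** Let $c_0=\sigma(\Lambda_1,\Lambda_2)/2$. One of the two sets, which we call $\Lambda$, satisfies $\sigma(x_n,\Lambda)\ge c_0$. Call the other one $\Lambda'$. Put
$$E_j=f^{-j}\Lambda,\qquad \rho_i=\sigma(x_i,E_{n-i})>0\qquad(0\le i\le n).$$
Let $w$ have law $\omega(x,E_n)$, and put $w_i=f^iw$.

By Lévy's theorem, $f^i$ maps Brownian motion from $x$ to a time change of Brownian motion from $x_i$. Also $z\in E_n$ if and only if $f^iz\in E_{n-i}$. Hence $w_i$ has law $\omega(x_i,E_{n-i})$. By Lemmas 3 and 4, the variables $T_i=\sigma(x_i,w_i)/\rho_i\ge1$ satisfy
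$$\mathbb P(T_i>t)\le Ct^{-\alpha}.\tag{6}$$
No independence between these variables will be needed.

For $0\le i<n$, put
$$Y_i=\sigma(x_i,w_i)+\log^+\frac{|f'(w_i)|\,\rho_i}{\rho_{i+1}} .$$
Lemma 5(a) gives $Y_i\le C+d\log T_i$. By (6), $\mathbb E\,Y_i^2\le C$ for every $i$.

Call $i$ *good* if $\sigma(x_i,\operatorname{Crit}f)\ge\beta$ and $\rho_i\le r$. By (3), there is $j_0=j_0(r)$ such that every point of $J$ is within $r/2$ of $E_j$ for $j\ge j_0$. Thus $\rho_i\le r$ for $i\le n-j_0$. Together with (V), this shows that at most $2\kappa n$ indices are not good.

For a good $i$, Lemma 5(b) gives $Y_i\le\sqrt r+\kappa$ on the event $\{T_i\le r^{-1/2}\}$. On the complementary event we use (6) and the Cauchy–Schwarz inequality. For small $r$ this gives
$$\mathbb E\,Y_i\le\sqrt r+\kappa+Cr^{\alpha/4}\le2\kappa .$$
Summing over all indices, and choosing $\kappa$ small, we obtain
$$\mathbb E\sum_{i<n}Y_i\le C\kappa n\le\varepsilon n/8.$$

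Put $b=n^{-2/\alpha}$. Each of the following events has probability at least $3/4$.

- $\sum_{i<n}Y_i\le\varepsilon n/2$. This follows from Markov's inequality.
- $T_0\le t_0$, for a constant $t_0$ determined by (6).
- $B(w_n,b)$ contains no critical value of $f^n$. Indeed, there are at most $(2d-2)n$ such values. Since $\rho_n\ge c_0$, Lemma 4 bounds the probability of failure by $Cn(b/c_0)^\alpha=O(1/n)$.

Fix a point $w\in E_n$ for which all three hold. The ratios $\rho_{i+1}/\rho_i$ telescope, and $\rho_n\le\pi$. Therefore
$$\sigma_n(x,w)\le\varepsilon/2,\qquad \sigma(x,w)\le t_0\rho_0,\qquad |(f^n)'(w)|\le\pi e^{\varepsilon n/2}/\rho_0.\tag{7}$$

**Step 2: closing the orbit.** We pull back a disc of polynomially small radius that avoids the critical values, a device from [PRS].

Let $g_1$ be the branch of $f^{-n}$ on $B(w_n,b)$ with $g_1(w_n)=w$. For large $n$ we have $b<c_0$, so this disc contains neither $x_n$ nor any point of $\Lambda'$. Hence $g_1$ omits $x$. Since $\Lambda'$ is forward invariant, each univalent map $f^i\circ g_1$ with $0\le i\le n$ omits $\Lambda'$. By (K) and (7), on $B(w_n,b/2)$ we have
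$$|(f^i\circ g_1)'|\le C/b,\qquad C^{-1}|g_1'(w_n)|\le|g_1'|\le C\rho_0/b.\tag{8}$$

Since $w_n\in\Lambda$, Lemma 2 and (5) provide branches
$$g_2:B(f^kw_n,r_0)\to B(w_n,C\theta^k),\qquad g_3:\widetilde D\to B(f^kw_n,r_0)$$
of $f^{-k}$ and $f^{-q_0}$. Then $g=g_1\circ g_2\circ g_3$ is a branch of $f^{-N}$ on $\widetilde D$. It is well defined for large $N$, because $\theta^k/b\to0$. For the same reason, (8) shows that every $y\in g(\widetilde D)$ satisfies
$$\max_{i\le n}\sigma(f^iy,w_i)=o(1),\qquad\sigma(y,w)\le\rho_0,\qquad|(f^n)'(y)|\le C|(f^n)'(w)| .$$

In particular $\sigma(x,y)\le(t_0+1)\rho_0\le(t_0+1)r\le r_*$ if $r$ is small. As $x\in D'$, we get $g(\widetilde D)\subset D$, so $W=g(D)$ is a loop. For $y\in W$ and large $N$, (7) now gives
$$\sigma_N(x,y)\le\frac\varepsilon2+o(1)+\frac{\pi(k+q_0)}N\le\varepsilon,\qquad \sigma(x,y)\,\ell(W)\le CL^{k+q_0}e^{\varepsilon n/2}\le e^{\varepsilon N}.$$
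This is (2). The case $x=z_*$ shows that $\mathcal W$ is nonempty. ∎

## 5. Proof of the closing lemma for interval maps

The $C^\infty$ case of the next lemma is an elementary estimate in the spirit of Yomdin [Yo].

**Lemma 6.** *Let $f$ be as in Theorem D(1). For every $\varepsilon>0$ there are $\beta,C>0$ with the following property. If $U$ is a compact interval and $|f^iU|\le\beta$ for $0\le i\le n$, then*
$$|U|\max_U|(f^n)'|\le Ce^{\varepsilon n}.$$

*Proof.* Suppose first that $f$ is $C^\infty$. Fix $r\ge2$ with $(2L)^{1/r}\le e^\varepsilon$.

We use the Landau–Kolmogorov inequality in the following form. If $u\in C^r[0,1]$ has oscillation at most $\beta$, and $\|u^{(r)}\|_\infty\le\beta M^r$ with $M\ge1$, then
$$\|u^{(k)}\|_\infty\le C_r\beta M^k\qquad(1\le k\le r).\tag{9}$$
To verify it, rescale a subinterval of length $1/M$ to unit length and compare $u$ with its Taylor polynomial.

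Let $u_0:[0,1]\to U$ be an affine bijection, and put $u_i=f^i\circ u_0$ and $M_i=(2L)^{i/r}$. We show by induction that $\|u_i^{(r)}\|_\infty\le\beta M_i^r$ for $i\le n$. This is clear for $i=0$.

By the chain rule, $u_{i+1}^{(r)}$ is $f'(u_i)\,u_i^{(r)}$ plus a fixed linear combination of terms
$$f^{(j)}(u_i)\,u_i^{(k_1)}\cdots u_i^{(k_j)},\qquad j\ge2,\quad k_1+\dots+k_j=r.$$
Each of these terms has at least two factors to which (9) applies. So, for small $\beta$,
$$\|u_{i+1}^{(r)}\|_\infty\le L\beta M_i^r+C(f,r)\beta^2M_i^r\le\beta M_{i+1}^r .$$
This completes the induction. Now apply (9) to $u_n$ with $k=1$.

Suppose next that $f$ is $C^1$ with non-flat critical points. This means that near each critical point $|f(x)|=|x|^l$, with $l>1$, in suitable $C^1$ coordinates on the source and target. For an interval $V$, consider the ratio
$$R(V)=|V|\max_V|f'|\,/\,|fV|.$$
In the local model it is at most $2l$. So it is uniformly bounded for short intervals, and it tends to $1$ uniformly as $|V|\to0$ away from the critical points. By exactness no critical point is periodic, so (V) applies. Hence, for small $\beta$,
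$$|U|\max_U|(f^n)'|\le\prod_{i<n}R(f^iU)\le Ce^{\varepsilon n}.\qquad∎$$

*Proof of Proposition 1 in the interval case.* Apply Lemma 6 with $\varepsilon/2$, and assume $\beta\le\varepsilon/2$. By exactness and compactness, there is $\gamma>0$ such that $|f^jV|>2\gamma$ for all $j\ge0$ and all intervals $V$ with $|V|\ge\beta$. There is also $q_1$ such that $f^{q_1}$ maps every interval of length at least $\gamma/2$ onto $[0,1]$. Put $n=N-q_1$.

Cut $[0,1]$ into finitely many closed intervals $U$ with $\gamma\le|f^nU|\le2\gamma$. To do so, move from left to right, cut whenever the image reaches length $\gamma$, and attach the remainder to the last piece. By the choice of $\gamma$, each piece satisfies $|f^iU|\le\beta$ for all $i\le n$.

In the interior of each $U$, choose a compact interval $W$ with $|f^nW|\ge\gamma/2$. These intervals form a horseshoe of length $N$. For $x\in U$ and $y\in W$,
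$$\sigma_N(x,y)\le\beta+q_1/N,\qquad|x-y|\,\ell(W)\le CL^{q_1}e^{\varepsilon n/2}.$$
This gives (2) for large $N$. ∎

## 6. Proofs of Theorems A and D(1)

We work in both settings. Put $\Phi=h-s\chi$ on $\mathcal M_J$. Fix $q\ge0$ such that $f^q(D')$ contains a neighbourhood of $J$ in $X$.

If $W$ is a loop of length $N$, change of variables gives
$$m(W\cap f^{-N}A)\ge\ell(W)^{-s}\,m(A)\qquad\text{for every Borel set }A\subset D.\tag{10}$$
Taking $A=D$ shows that $\sum_{W\in\mathcal W}\ell(W)^{-s}\le1$ for every horseshoe $\mathcal W$.

### Horseshoes and invariant measures

**Lemma 7.** *Let $\mathcal W$ be a horseshoe of length $N$, and let $(p_W)$ be a positive probability vector. Suppose that a closed ball $\mathcal B\subset\mathcal M$ contains $\delta_y^N$ for every $y\in\bigcup\mathcal W$. Then there is an ergodic $\nu\in\mathcal M_J\cap\mathcal B$ with*
$$Nh(\nu)\ge-\sum p_W\log p_W,\qquad N\chi(\nu)\le\sum p_W\log\ell(W).$$
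*In the rational case, $\nu$ is supported on a uniformly expanding compact set.*

*Proof.* Let $K$ be the compact set of points whose $f^N$-orbit stays in $\bigcup\mathcal W$. The itinerary map is a continuous factor map from $(K,f^N)$ onto the full shift. Lift the Bernoulli measure with weights $p_W$ to an ergodic measure $\nu_0$ on $K$, and put $\nu=\int\delta_y^N\,d\nu_0(y)$.

Then $\nu$ is ergodic for $f$, and it lies in $\mathcal B$ by convexity. The inequalities follow from $Nh(\nu)=h(f^N,\nu_0)$ and $N\chi(\nu)=\int\log|(f^N)'|\,d\nu_0$.

In the rational case, the inverse branches uniformly contract the hyperbolic metric of $\widetilde D$. So $\bigcup_{i<N}f^iK$ is uniformly expanding, and hence lies in $J$. ∎

**Lemma 8.** *Let $\mu\in\mathcal M_J$. Then $\chi(\mu)\ge0$ and $\Phi(\mu)\le0$. For every $\varepsilon>0$ there is a horseshoe $\mathcal W$, of some length $N$, such that for all $y\in W\in\mathcal W$,*
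$$\#\mathcal W\ge e^{N(h(\mu)-\varepsilon)},\qquad\|\delta_y^N-\mu\|\le\varepsilon,\qquad\ell(W)\le e^{N(\chi(\mu)+\varepsilon)}.\tag{11}$$

*Proof.* We first obtain the first two inequalities in (11).

Suppose that $\mu$ is ergodic. We use Katok's counting argument [Ka]. Choose a finite partition $\xi$ of $X$ with $\mu(\partial\xi)=0$ and $h(\mu,\xi)>h(\mu)-\varepsilon/4$. Choose $\kappa>0$ so that, for large $n$, at most $e^{\varepsilon n/4}$ names of length $n$ differ from a given $\xi$-name in at most $2\kappa n$ places. Choose $\beta>0$ so that the closed $\beta$-neighbourhood of $\partial\xi$ has measure less than $\kappa$.

Let $G_n$ be the set of $x\in J$ such that:

- $\|\delta_x^n-\mu\|\le\varepsilon/2$;
- at most $\kappa n$ of the first $n$ iterates of $x$ lie within $\beta$ of $\partial\xi$;
- the $n$-cylinder of $x$ has measure at most $e^{-n(h(\mu)-\varepsilon/4)}$.

By the theorems of Birkhoff and Shannon–McMillan–Breiman, $\mu(G_n)\ge1/2$ for large $n$. If $x,y\in G_n$ and $\sigma_n(x,y)\le\kappa\beta$, their names differ in at most $2\kappa n$ places. Hence a maximal subset $S\subset G_n$ whose mutual $\sigma_n$-distances exceed $\kappa\beta$ has at least $\frac12e^{n(h(\mu)-\varepsilon/2)}$ points.

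For each $x\in S$ choose $x'\in D'\cap J$ with $f^qx'=x$. Apply Proposition 1 to these points, with $N=n+q$ and accuracy $\min\{\kappa\beta,\varepsilon\}/4$. For large $n$, distinct points receive distinct loops, by the triangle inequality for $\sigma_N$. These loops satisfy the first two inequalities in (11). Note that this works for *every* large $N$.

For general $\mu$, the ergodic decomposition gives ergodic measures $\mu_1,\dots,\mu_k\in\mathcal M_J$, with repetitions allowed, whose average is within $\varepsilon/2$ of $\mu$ and has entropy at least $h(\mu)-\varepsilon/2$. Take horseshoes $\mathcal W_1,\dots,\mathcal W_k$ for these measures, with a common length and accuracy $\varepsilon/2$. The concatenations of $W_1\in\mathcal W_1,\dots,W_k\in\mathcal W_k$ form the required horseshoe.

Finally, $\chi$ is upper semicontinuous on all of $\mathcal M$, and $\log|(f^N)'(y)|=N\chi(\delta_y^N)$. Since $\ell(W)\ge1$ for every loop, letting $\varepsilon\to0$ gives $\chi(\mu)\ge0$. Upper semicontinuity then gives the third inequality in (11), provided the first two are obtained with a sufficiently small $\varepsilon$. Combining (11) with $\sum\ell(W)^{-s}\le1$ gives $\Phi(\mu)\le0$. ∎

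**Lemma 9.** *For every $\varepsilon>0$ there are $\eta>0$ and $n_0$ with the following property. Let $n\ge n_0$ and $\lambda\in\mathcal M$. Let $A$ be a nonempty Borel set whose points satisfy*
$$\|\delta_x^n-\lambda\|\le\varepsilon\quad\text{and}\quad\sigma(f^ix,J)\le\eta\quad(0\le i<n).$$
*Then there is $\nu\in\mathcal M_J$ with $\|\nu-\lambda\|\le3\varepsilon$ and $m(A)\le e^{n(\Phi(\nu)+3\varepsilon)}$.*

*Proof.* Put $A'=D'\cap f^{-q}A$ and $N=n+q$. For small $\eta$ we have $f^qA'=A$. Since $J$ is completely invariant, the first $q$ iterates of points of $A'$ are as close to $J$ as we wish when $\eta$ is small. So Proposition 1 applies to every point of $A'$.

Let $\mathcal W$ be the horseshoe formed by the loops assigned to these points. By (2), the set $A'$ is covered by balls of radii $e^{\varepsilon N}/\ell(W)$, one for each $W\in\mathcal W$. Therefore
$$m(A)\le L^{sq}m(A')\le Ce^{s\varepsilon N}\sum_{W\in\mathcal W}\ell(W)^{-s}.$$
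Also, for $y\in\bigcup\mathcal W$ and large $n$, we have $\|\delta_y^N-\lambda\|\le2\varepsilon+\pi q/N\le3\varepsilon$.

Apply Lemma 7 with $p_W$ proportional to $\ell(W)^{-s}$. It gives $\nu$ within $3\varepsilon$ of $\lambda$ such that
$$\log\sum\ell(W)^{-s}\le N\Phi(\nu)\le n\Phi(\nu).$$
Since $s\le2$, the lemma follows. ∎

### The Fatou set

By Sullivan's theorem [Su] and the classification of periodic Fatou components, the limit $\tau_z=\lim_n\delta_z^n$ exists at every point $z$ of the Fatou set. It is either an ergodic measure on the Fatou set, or the measure on a parabolic cycle. In the second case $\tau_z\in\mathcal M_J$ and $\Phi(\tau_z)=0$. Since $\Phi$ is affine, in both cases
$$F(t\nu+(1-t)\tau_z)=t\Phi(\nu)\qquad(\nu\in\mathcal M_J,\ 0\le t\le1).\tag{12}$$

By equicontinuity of the iterates, the convergence to $\tau_z$ is locally uniform, and $z\mapsto\tau_z$ is continuous. By Birkhoff's theorem, every ergodic measure on the Fatou set equals some $\tau_z$.

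If $J=X$, which includes the interval case, all terms involving $\tau$ below are absent.

### The lower bound

Let $\mathcal G$ be open, and let $\mu=t\nu+(1-t)\tau\in\mathcal G$ be as in the definition of $F$. Fix a small $\varepsilon>0$, and take a horseshoe $\mathcal W$ of length $N$ for $\nu$ from Lemma 8.

If $t=1$, put $V=D$. Otherwise consider the set of Fatou points $z$ with $\|\tau_z-\tau\|<\varepsilon$. It is nonempty, open and backward invariant. By Montel's theorem it meets the interior of $D$. Let $V\subset D$ be a closed disc contained in it.

Put $j=\lfloor tn/N\rfloor$ and
$$A_n=\Bigl\{x:\ f^{iN}x\in\bigcup\mathcal W\ \text{ for }0\le i<j,\quad f^{jN}x\in V\Bigr\}.$$
Uniformly on $A_n$ we have $\|\delta_x^n-\mu\|\le\varepsilon+o(1)$. So $\delta_x^n\in\mathcal G$ on $A_n$ when $\varepsilon$ is small and $n$ is large. By (10) and (11),
$$m(A_n)\ge m(V)\Bigl(\sum_W\ell(W)^{-s}\Bigr)^j\ge m(V)\,e^{jN(\Phi(\nu)-3\varepsilon)}.$$
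Let $n\to\infty$, then $\varepsilon\to0$, and then take the supremum over $\mu$. We obtain
$$\liminf_n\frac1n\log m\{x:\delta_x^n\in\mathcal G\}\ge\sup_{\mathcal G}F=-\inf_{\mathcal G}I .$$

### The upper bound

Let $\mathcal C$ be closed, and fix $\varepsilon>0$. Take $\eta$ and $n_0$ from Lemma 9. Increase $n_0$ so that $\|\delta_z^j-\tau_z\|\le\varepsilon$ whenever $j\ge n_0$ and $\sigma(z,J)\ge\eta$. Cover $\mathcal M$ by finitely many balls of radius $\varepsilon$.

For $x$ with $\delta_x^n\in\mathcal C$, let $k$ be the first time less than $n$ at which $\sigma(f^kx,J)>\eta$. Put $k=n$ if there is no such time. Sort these points according to the value of $k$ and, when $k\ge n_0$, according to the first ball of the cover that contains $\delta_x^k$. This gives $O(n)$ classes.

Let $A$ be a nonempty class, let $x\in A$, and let $n$ be large.

- If $k\ge n_0$, apply Lemma 9 at time $k$ to obtain $\nu$, and put $\mu=\frac kn\nu+(1-\frac kn)\tau_{f^kx}$. The last term is absent if $k=n$.
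- If $k<n_0$, put $\mu=\tau_{f^kx}$, so that $F(\mu)=0$.

In both cases, using (12),
$$\|\mu-\delta_x^n\|\le4\varepsilon+\pi n_0/n\le5\varepsilon,\qquad m(A)\le e^{n(F(\mu)+3\varepsilon)}.$$
Summing over the classes gives
$$\limsup_n\frac1n\log m\{x:\delta_x^n\in\mathcal C\}\le3\varepsilon+\sup\{F(\mu):\operatorname{dist}(\mu,\mathcal C)\le5\varepsilon\}.$$
By compactness of $\mathcal M$ and (1), the limit of the right side as $\varepsilon\to0$ is at most $-\inf_{\mathcal C}I$. This proves Theorems A and D(1). ∎

## 7. Proofs of Theorems B and C

*Proof of Theorem B.* (1) The discs in Proposition 1 do not depend on $\varepsilon$. So there is a sequence $\varepsilon_n'\to0$ with the following property. For all large $n$ and every $x'\in D'\cap J$, some loop of length $n$ lies within $\sigma_n$-distance $\varepsilon_n'$ of $x'$.

Choose $x_j'\in D'\cap J$ with $f^qx_j'=x_j$, and let $g_j(D)$ be such a loop of length $n_j$ for $x_j'$. The map $g_1\circ\dots\circ g_k:\widetilde D\to D$ has an attracting fixed point $y$, by the Schwarz lemma. Then $p=f^qy$ is a repelling fixed point of $f^{n_1+\dots+n_k}$. It satisfies the required estimates with $\varepsilon_n=\varepsilon_n'+\pi q/n$.

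(2) Take a horseshoe of length $N$ for $\mu$ from Lemma 8. Each of its loops contains a repelling fixed point $y$ of $f^N$, and $\|\delta_y^N-\mu\|\le\varepsilon$. This proves the density of repelling cycles.

Lemma 7, with equal weights, gives an ergodic measure $\nu$ on a uniformly expanding compact set, with $\|\nu-\mu\|\le\varepsilon$ and $h(\nu)\ge h(\mu)-\varepsilon$. Entropy is upper semicontinuous for rational maps [Ly], so $h(\nu)\to h(\mu)$ as $\varepsilon\to0$. ∎

*Proof of Theorem C.* Extend $\varphi$ continuously to the sphere. Put $\Psi(\mu)=h(\mu)+\int\varphi\,d\mu$ on $\mathcal M_J$, and $\Psi=-\infty$ elsewhere. This function is upper semicontinuous [Ly], and $\sup\Psi=P(\varphi)$. We claim that, for open $\mathcal G$ and closed $\mathcal C$,
$$\liminf_n\frac1n\log\inf_{z\in J}Z_n(z,\mathcal G)\ge\sup_{\mathcal G}\Psi,\qquad\limsup_n\frac1n\log\sup_{z\in J}Z_n(z,\mathcal C)\le\sup_{\mathcal C}\Psi.\tag{13}$$

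For the first inequality, let $\mu\in\mathcal G\cap\mathcal M_J$, and take a horseshoe $\mathcal W$ of length $N$ from Lemma 8. Write $n=jN+q'$ with $q\le q'<q+N$. Every $z\in J$ has a preimage under $f^{q'}$ in $D$. Pull this point back through all sequences of $j$ loops. This gives $(\#\mathcal W)^j$ distinct points $y\in f^{-n}z$, each with $\|\delta_y^n-\mu\|\le\varepsilon+o(1)$. The inequality follows from (11) as $\varepsilon\to0$.

For the second inequality, fix $\kappa>0$ and take $\beta$ from (V). Choose $\gamma>0$ so that $f$ is injective on $B(x,2\gamma)$ whenever $\sigma(x,\operatorname{Crit}f)\ge\beta$. For $x\in J$, consider the preimages $y\in f^{-n}z$ with $\max_{i<n}\sigma(f^ix,f^iy)\le\gamma$. Counting backwards from $z$, there is at most one choice at each step, except at the at most $\kappa n$ times when $f^ix$ is within $\beta$ of a critical point. So there are at most $d^{\kappa n}$ such preimages, with multiplicity.

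Let $\mathcal B\subset\mathcal M$ be a closed ball. Let $R_n$ be a largest $(n,\gamma)$-separated set of points $y\in J$ with $\delta_y^n\in\mathcal B$. The preceding count gives
$$Z_n(z,\mathcal B)\le d^{\kappa n}\,\#R_n\,\exp\Bigl(n\max_{\mu\in\mathcal B}\int\varphi\,d\mu\Bigr).$$
Suppose that $R_n$ is nonempty for infinitely many $n$. By Misiurewicz's proof of the variational principle [W, Theorem 8.6], some accumulation point of the measures $(\#R_n)^{-1}\sum_{y\in R_n}\delta_y^n$ is invariant and has entropy at least $\limsup\frac1n\log\#R_n$. By convexity it lies in $\mathcal B\cap\mathcal M_J$. Letting $\kappa\to0$, we obtain in all cases
$$\limsup_n\frac1n\log\sup_{z\in J}Z_n(z,\mathcal B)\le\sup_{\mathcal B\cap\mathcal M_J}h+\max_{\mu\in\mathcal B}\int\varphi\,d\mu .$$
Covering $\mathcal C$ by finitely many small balls and using upper semicontinuity proves (13).

Taking $\mathcal G=\mathcal C=\mathcal M$ shows that $\frac1n\log Z_n(z,\mathcal M)\to P(\varphi)$ uniformly in $z$. So (13) gives the LDP for preimages.

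If $\mathcal L_\varphi^*m_\varphi=\lambda m_\varphi$, then
$$m_\varphi\{y:\delta_y^n\in\mathcal A\}=\lambda^{-n}\int Z_n(z,\mathcal A)\,dm_\varphi(z).$$
The case $\mathcal A=\mathcal M$ gives $\log\lambda=P(\varphi)$, and (13) then gives the LDP for $m_\varphi$. The measure of maximal entropy is such an eigenmeasure for $\varphi=0$ [Ly]. ∎

## 8. Proof of Theorem D(2)

We construct a map for which almost every orbit falls exponentially fast into a Cantor set of positive measure. After entering that set, all orbits have the same non-convergent Birkhoff averages.

### Construction

We work on $[-1,1]$. Put $p=r+1$. Fix a $C^\infty$ homeomorphism $\psi$ of $[0,1]$ such that:

- $\psi'>0$ on $(0,1)$, and $\psi(1-t)=1-\psi(t)$;
- $\psi(t)=t^p$ near $0$, and $\psi$ is affine near $1/2$.

To *interpolate* on $[x_0,x_1]$ means to set
$$f(x)=f(x_0)+\bigl(f(x_1)-f(x_0)\bigr)\,\psi\Bigl(\frac{x-x_0}{x_1-x_0}\Bigr).$$
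Let $a>0$ be small, and put $\lambda=2\psi'(1/2)/a$. Constants denoted by $c$ are positive and independent of $a$. Fix a sequence $(b_j)_{j\ge0}$ of zeros and ones whose averages $\frac1n\sum_{j<n}b_j$ have lower limit $0$ and upper limit $1$.

Put $f(ia)=(-1)^{i+1}$ for $0\le i\le8$, and interpolate between these points. Let $t_i=(2i+\frac12)a$ for $0\le i\le3$. There is $\kappa\in(0,1)$, independent of $a$, such that
$$f(t_i+y/\lambda)=y\qquad(|y|\le\kappa).$$
We call these four intervals the *affine pieces*. For small $a$, the map $f$ acts as the shift on the Cantor set
$$\Lambda=\Bigl\{\sum_{j\ge0}t_{\omega_j}\lambda^{-j}:\ \omega_j\in\{0,1,2,3\}\Bigr\}\subset(0,7a).$$
Write $\Lambda^i=t_i+\Lambda/\lambda$ for its four parts.

Let $Y\subset\Lambda$ be the Cantor set defined by $\omega_j\in\{2b_j,2b_j+1\}$ for all $j$. For each $j\ge1$ it has $2^{j-1}$ gaps of generation $j$. Their lengths are comparable to $\lambda^{-j}$, uniformly in $a$.

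Construct a Cantor set $K$ from $[9a,1]$ by removing, at step $j\ge1$, a central gap of length $\lambda^{-j/p}$ from each of the $2^{j-1}$ remaining intervals. For small $a$ we have $|K|\ge1/2$. Let $f:K\to Y$ be the increasing homeomorphism that matches generations of gaps. Interpolate on the gaps of $K$ and on $[8a,9a]$. Finally, put $f(-x)=f(x)$ and $K^*=K\cup(-K)$.

The map has $18$ intervals of strict monotonicity, and it is $C^r$. Indeed, the derivatives of orders $1,\dots,r$ vanish at the ends of each interpolation interval, and they are $O(\lambda^{-j/p})$ on the gaps of generation $j$. So they extend continuously by zero to $K^*$. Each extension is the derivative of the preceding function, as one sees by integrating gap by gap and, for the first derivative, using $|Y|=0$.

### Orbits enter $K^*$ exponentially fast

Put
$$Z=\Lambda\cup\{-1,1\},\qquad\beta=1-\frac1{2p},\qquad u(x)=\operatorname{dist}(x,Z)^{-\beta}.$$
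Then $u\ge1/2$. For small $a$ it is integrable, because $\sum_j4^j\lambda^{-j/(2p)}<\infty$. We claim that
$$|f'(x)|\,u(fx)\ge c\,\lambda^{1/(2p)}\,u(x)\qquad\text{for almost every }x\notin K^*.\tag{14}$$

Consider an interpolation interval of length $l$ whose image has length $H$. The endpoints of the image lie in $Z$, and $\psi'\ge c\min\{\psi,1-\psi\}^\beta$. So on this interval
$$|f'(x)|\,u(fx)\ge cH^{1-\beta}/l.\tag{15}$$
There are three cases.

- On a gap of $K$ or $-K$ of generation $j$, the right side of (15) is at least $c\lambda^{j/(2p)}$. The gap is flanked by intervals of the construction of length at least $2^{-j-1}$, so $u(x)\le2^{j+1}$. This gives (14) when $\lambda^{1/(2p)}\ge2$.
- On $[-9a,9a]$, outside the four affine pieces, the right side of (15) is at least $c/a$, while $\operatorname{dist}(x,Z)\ge ca$. This gives (14).
- On the $i$-th affine piece, the nearest point of $Z$ lies in $\Lambda^i$. Hence $u(x)\le\lambda^\beta u(fx)$. Since $f'=\lambda$ there, (14) follows.

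Fix $a$ so small that $c\lambda^{1/(2p)}\ge36$ in (14). Let $A_n$ be the set of $x$ with $f^ix\notin K^*$ for $0\le i<n$. Changing variables on the $18$ monotone branches gives $\int_{A_{n+1}}u\le\frac12\int_{A_n}u$. Therefore
$$|A_n|\le C\,2^{-n}.\tag{16}$$

### Exactness

Let $U$ be a nondegenerate interval. By (16), there is $i$ such that infinitely many points of $U$ lie in $f^{-i}K^*$. Since $f$ is finite-to-one, $f^{i+1}U$ contains two distinct points of $\Lambda$. A later image of $U$ therefore meets two different sets $\Lambda^j$. It contains a decreasing branch between them, and this branch maps onto $[-1,1]$.

### Failure of the LDP

Choose a continuous $\varphi:[-1,1]\to[0,1]$ that equals $0$ on $\Lambda^0\cup\Lambda^1$ and $1$ on $\Lambda^2\cup\Lambda^3$. Then $\varphi(f^{j+1}x)=b_j$ for all $x\in K^*$ and $j\ge0$. Consider the closed and open sets
$$\mathcal C=\Bigl\{\mu:\int\varphi\,d\mu\ge\tfrac34\Bigr\}\ \subset\ \mathcal G=\Bigl\{\mu:\int\varphi\,d\mu>\tfrac12\Bigr\}.$$

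Along a sequence of $n$ for which the averages of $(b_j)$ tend to $1$, we eventually have $K\subset\{x:\delta_x^n\in\mathcal C\}$. An LDP with rate function $I$ would therefore give $\inf_{\mathcal C}I=0$, and so $\inf_{\mathcal G}I=0$.

Now take a sequence of $n$ for which the averages tend to $0$. Every $x\notin A_{\lfloor n/4\rfloor}$ satisfies $S_n\varphi(x)\le n/4+o(n)$. By (16), along this sequence we eventually have
$$|\{x:\delta_x^n\in\mathcal G\}|\le C\,2^{-n/4}.$$
This contradicts the lower bound in the LDP. ∎
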